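\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\setlist[enumerate]{nosep}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{re}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\OF}{\mathcal{O}_{F}}
\newcommand{\nr}{\mathrm{N}}
\numberwithin{equation}{section}

\begin{document}
\title[Degree bounds for universal diagonal lattices]{Indecomposables and degree bounds for universal diagonal lattices over totally real number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11E12, 11E20; Secondary 11R80, 11H06}
\keywords{universal quadratic forms, Kitaoka's conjecture, indecomposables, ADC lattices}

\begin{abstract}
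Let $F$ be a totally real number field of large degree $d$. We prove that every universal diagonal quadratic form over $F$ has more than $\log d/(50\log\log d)$ variables. No condition is imposed on the discriminant, the units or the subfields of $F$. Hence, for every $n$, universal diagonal forms in $n$ variables exist only in bounded degree. This extends to arbitrary diagonal forms of any fixed rank the degree bounds in Siegel's theorem on sums of squares and in Kitaoka's conjecture. We also bound from below the number of square classes of indecomposable integers of $F$. For fields of bounded root discriminant this number grows exponentially with $d$, and so the rank of a universal diagonal form grows at least exponentially.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A totally positive definite integral quadratic form over a totally real number field $F$ is called \emph{universal} if it represents all totally positive integers of $F$. Siegel \cite{siegel} showed in 1945 that a sum of squares can be universal only over $\mathbb{Q}$ and $\mathbb{Q}(\sqrt5)$. Kitaoka conjectured that only finitely many fields admit a universal classical ternary form. This was recently proved by Kala, Kominers, Oller and Yatsyna \cite{kkoy}: the fields are the three quadratic fields found by Chan, Kim and Raghavan \cite{ckr}.

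Finiteness does not persist in higher rank, because Kim \cite{kim-octonary} constructed universal diagonal forms in eight variables over infinitely many real quadratic fields. What can persist is the bound on the degree. One is thus led to ask whether, for each $n$, the fields admitting a universal form in $n$ variables have bounded degree.

The same question arises from Euclidean forms. He \cite{he} proved that norm Euclidean lattices have class number one, and deduced that a positive definite norm Euclidean lattice of rank at least three can exist only if $[F:\mathbb{Q}]\le5$. Norm Euclidean forms are ADC \cite[Theorem 8]{clark}, which in rank at least four means that they are universal. For ADC and universal lattices, however, class number one is not available.

Large ranks are known to be necessary over many fields. This was shown for infinitely many real quadratic fields by Blomer and Kala \cite{blomer-kala}, for almost all of them by Kala, Yatsyna and \.Zmija \cite{kyz}, and for infinitely many fields of each degree $d\ge2$ by Yatsyna \cite{yatsyna}; see also the survey \cite{kala}. These results concern families in which the degree is fixed. We know of no published bound on the degree for any rank $n\ge4$, even for diagonal forms (cf.\ \cite[\S1]{kkoy}).

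In this paper, we answer the question for diagonal forms of every rank (Theorem \ref{thm:rank}). Such forms are governed by the indecomposable integers of $F$. Siegel's proof shows that the indecomposables are all squares only over $\mathbb{Q}$ and $\mathbb{Q}(\sqrt5)$. A main step in \cite{kkoy} determines the fields in which they lie in the two square classes of $1$ and $2$. We show that they occupy exponentially many square classes when the root discriminant is bounded (Theorem \ref{thm:classes} and Corollary \ref{cor:exponential}).

We now fix the notation. Throughout, $F$ is a totally real number field of degree $d\ge2$, with real embeddings $\sigma_1,\ldots,\sigma_d$, ring of integers $\OF$ and discriminant $\Delta_F$. We put
\begin{align*}
\delta_F=\Delta_F^{1/d}\quad\text{and}\quad \ell=1+\log\delta_F .
\end{align*}
Let $\OF^{+}$ be the set of totally positive elements of $\OF$. An element of $\OF^{+}$ is \emph{indecomposable} if it is not a sum of two elements of $\OF^{+}$. We write $s(F)$ for the number of classes in $F^{\times}/F^{\times2}$ that contain an indecomposable; it is finite by Lemma \ref{lem:upper}. All constants implied by $\ll$ are absolute and effectively computable.

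\begin{defn}
Let $L$ be a totally positive definite $\OF$-lattice with quadratic form $Q$, and assume that $Q(L)\subseteq\OF$. We call $L$ \emph{universal} if $\OF^{+}\subseteq Q(L)$, and \emph{ADC} if $Q(FL)\cap\OF=Q(L)$. We call $L$ \emph{diagonal} if it is an orthogonal sum of lattices of rank one, which need not be free.
\end{defn}

If $L$ is universal and diagonal of rank $n$, then each indecomposable is represented by one of the $n$ summands. Hence
\begin{align}\label{eq:s-le-n}
s(F)\le n .
\end{align}

\begin{thm}\label{thm:rank}
There is an effectively computable absolute constant $d_0$ with the following property. If $F$ is a totally real number field of degree $d\ge d_0$ and $L$ is a universal diagonal $\OF$-lattice of rank $n$, then
\begin{align*}
n>\frac{\log d}{50\log\log d}.
\end{align*}
\end{thm}

\begin{cor}\label{cor:degree}
For every $n$, there is an effectively computable $d(n)$ such that a totally real number field of degree greater than $d(n)$ admits
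\begin{enumerate}[label=\rm(\roman*), leftmargin=*]
\item no universal diagonal lattice of rank at most $n$;
\item no positive definite diagonal ADC lattice of rank $m$ with $4\le m\le n$.
\end{enumerate}
\end{cor}

Unless the discriminant is very large, the next theorem and \eqref{eq:s-le-n} give a much stronger bound on the rank.

\begin{thm}\label{thm:classes}
There are effectively computable absolute constants $c,C>0$ such that every totally real number field $F$ of degree $d\ge2$ satisfies
\begin{align*}
s(F)\ge d^{-C}\exp\left(\frac{c\,d}{\ell^{2}\log^{3}(2\ell)}\right).
\end{align*}
\end{thm}

\begin{cor}\label{cor:exponential}
For every $\delta>1$, there is $c_\delta>1$ such that
\begin{align*}
c_\delta^{\,d}\le s(F)\le(4\delta^{2})^{d}
\end{align*}
for all but finitely many totally real number fields $F$ with $\delta_F\le\delta$. Over these fields, every universal diagonal lattice has rank at least $c_\delta^{\,d}$.
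\end{cor}

\begin{re}
(i) For large $\delta$, class field towers supply infinitely many totally real fields with $\delta_F\le\delta$; see \cite{martinet}. Theorem \ref{thm:classes} also gives $s(F)\ge\exp(d^{\eta})$ for large $d$ whenever $\log\delta_F\le d^{1/2-\eta}$ with $0<\eta<1/2$ fixed. This includes the real cyclotomic fields.

(ii) By Kim's examples, bounded degree cannot be replaced by finiteness in Corollary \ref{cor:degree} when $n\ge8$.

(iii) The proofs use the diagonal hypothesis through \eqref{eq:s-le-n}, and they do not settle the question for arbitrary lattices. We do not expect the bound in Theorem \ref{thm:rank} to be sharp.
\end{re}

The proofs compare two estimates. We choose a weighted trace whose minimum on $\OF^{+}$ is as large as possible. Perturbing the weights shows that many elements are nearly minimal. On the other hand, if $ay^2$ and $az^2$ are nearly minimal and $y,z$ are slightly correlated, then $a(y^2-yz+z^2)$ has less than twice the minimal trace, and so it is indecomposable. If $s(F)$ is small, this produces many points of small height on a curve of large degree, and an interpolation determinant rules them out.

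The use of elements of minimal trace goes back to Siegel \cite{siegel}, and the elements $y^2\pm y+1$ play a role like that of $y^2-yz+z^2$ in \cite[\S3]{kkoy}. The determinant argument follows Bombieri and Pila \cite{bombieri-pila} and Laurent \cite{laurent}. Correlated pairs are found with a rank argument of Alon \cite{alon}. We prove the forms of these tools that we need.

The remaining sections are arranged as follows. Section \ref{sec:trace} introduces the extremal trace and bounds the number of nearly minimal elements from below. Section \ref{sec:squares} bounds the number of such elements in one square class from above. In Section \ref{sec:classes}, we prove Theorem \ref{thm:classes} and Corollary \ref{cor:exponential}. In Section \ref{sec:degree}, we treat arbitrary discriminants and prove Theorem \ref{thm:rank} and Corollary \ref{cor:degree}.

\section{Extremal traces and nearly minimal elements}\label{sec:trace}

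For $t=(t_1,\ldots,t_d)\in\mathbb{R}_{>0}^{d}$ with $t_1\cdots t_d=1$, put
\begin{align*}
\mu(t)=\min_{\alpha\in\OF^{+}}\sum_{i=1}^{d}t_i\sigma_i(\alpha).
\end{align*}
This function is continuous and invariant under multiplication of $t$ by squares of units. By Dirichlet's unit theorem, it attains its maximum. For the rest of the paper, we fix a point $t$ at which it does so, and write $\mu=\mu(t)$. For $\alpha\in F$, put
\begin{align*}
x_i(\alpha)=\frac{t_i\sigma_i(\alpha)}{\mu}
\quad\text{and}\quad
T(\alpha)=\sum_{i=1}^{d}x_i(\alpha).
\end{align*}

\begin{lem}\label{lem:trace}
The following hold.
\begin{enumerate}[label=\rm(\roman*), leftmargin=*]
\item If $\alpha\in\OF^{+}$, then $T(\alpha)\ge1$. If moreover $T(\alpha)<2$, then $\alpha$ is indecomposable.
\item $\mu\le d\,\delta_F$.
\item If $\alpha\in\OF^{+}$ and $T(\alpha)\le2$, then for every $I\subseteq\{1,\ldots,d\}$,
\begin{align*}
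\prod_{i\in I}\bigl(d\,x_i(\alpha)\bigr)\ge e^{-d\ell}.
\end{align*}
\item Let $w\in\mathbb{R}^{d}$ and $\overline{w}=(w_1+\cdots+w_d)/d$. There is $\alpha\in\OF^{+}$ with
\begin{align*}
\sum_{i=1}^{d}e^{w_i}x_i(\alpha)\le e^{\overline{w}}.
\end{align*}
\end{enumerate}
\end{lem}

\begin{proof}
(i) This follows from the definition of $\mu$ and the additivity of $T$.

(ii) By Minkowski's theorem, there is $y\in\OF\setminus\{0\}$ such that $t_i\sigma_i(y)^2\le\delta_F$ for all $i$. Take $\alpha=y^2$ in the definition of $\mu$.

(iii) By (ii), the product over all $i$ equals $\nr_{F/\mathbb{Q}}(\alpha)(d/\mu)^d\ge\delta_F^{-d}$. Since $u\le e^{u/e}$ for $u>0$, the product over $i\notin I$ is at most $e^{2d/e}\le e^{d}$.

(iv) The numbers $t_i'=t_ie^{w_i-\overline{w}}$ have product $1$, so $\mu(t')\le\mu$.
\end{proof}

For $0<\varepsilon\le1$, we consider the finite nonempty set
\begin{align*}
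A(\varepsilon)=\{\alpha\in\OF^{+}\mid T(\alpha)\le1+\varepsilon\}.
\end{align*}

\begin{prop}\label{prop:many}
For $0<\varepsilon\le1$, we have $|A(\varepsilon)|\ge2^{\lfloor\varepsilon d/(64\ell)\rfloor}$.
\end{prop}

\begin{proof}
Put $k=\lfloor\varepsilon d/(64\ell)\rfloor$ and $h=32\ell$. We may assume that $k\ge1$. For $\alpha\in A(\varepsilon)$, let
\begin{align*}
Z(\alpha)=\{i\mid d\,x_i(\alpha)\le e^{-h/2}\}.
\end{align*}
By Lemma \ref{lem:trace}(iii), $|Z(\alpha)|\le2d\ell/h=d/16$.

Let $(i_1,\ldots,i_k)\in\{1,\ldots,d\}^{k}$, and let $w_i$ be $h$ times the number of occurrences of $i$ in this sequence. Then $\overline{w}=kh/d\le\varepsilon/2$. Choose $\alpha$ as in Lemma \ref{lem:trace}(iv). Since $e^{mh}\ge1+m(e^{h}-1)$ for every integer $m\ge0$, we have
\begin{align*}
T(\alpha)+(e^{h}-1)\sum_{\nu=1}^{k}x_{i_\nu}(\alpha)\le e^{\overline{w}}\le1+2\overline{w}\le1+\varepsilon .
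\end{align*}
Thus $\alpha\in A(\varepsilon)$. As $T(\alpha)\ge1$ and $h\ge32$, we also obtain
\begin{align*}
\sum_{\nu=1}^{k}d\,x_{i_\nu}(\alpha)\le\frac{2kh}{e^{h}-1}\le\frac{k}{2}\,e^{-h/2}.
\end{align*}
Hence $i_\nu\in Z(\alpha)$ for at least $k/2$ values of $\nu$.

For a fixed $\alpha\in A(\varepsilon)$, the proportion of sequences with this property is at most $2^{k}16^{-k/2}=2^{-k}$. Every sequence has the property for some $\alpha\in A(\varepsilon)$, so $|A(\varepsilon)|\ge2^{k}$.
\end{proof}

\section{Square values of $y^2-yz+z^2$}\label{sec:squares}

In this section, $a$ denotes a totally positive element of $F$. The set
\begin{align*}
\Lambda_a=\{y\in F\mid ay^2\in\OF\}
\end{align*}
is a fractional ideal, and $ayz\in\OF$ for all $y,z\in\Lambda_a$, as one sees by taking valuations. Put $\varphi_i(y)=x_i(a)^{1/2}\sigma_i(y)$. Then
\begin{align*}
\varphi_i(y)\varphi_i(z)=x_i(ayz)
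\quad\text{and}\quad
\langle y,z\rangle:=\sum_{i=1}^{d}\varphi_i(y)\varphi_i(z)=T(ayz).
\end{align*}
By Lemma \ref{lem:trace}(i), $\langle y,y\rangle\ge1$ for $y\in\Lambda_a\setminus\{0\}$. For $0<\varepsilon\le1$, let
\begin{align*}
S_a(\varepsilon)=\{y\in\Lambda_a\setminus\{0\}\mid\langle y,y\rangle\le1+\varepsilon\}.
\end{align*}
For nonzero $y,z\in\Lambda_a$, we write
\begin{align*}
q(y,z)=a(y^2-yz+z^2)\in\OF^{+}.
\end{align*}

The point of the first lemma is that its last term decays exponentially in the number $r$ of conditions.

\begin{lem}\label{lem:determinant}
Let $r\ge1$, let $z_1,\ldots,z_r$ be distinct nonzero elements of $\Lambda_a$, and let $Y$ be a nonempty subset of $S_a(1)$. Suppose that the elements $q(y,z_j)$, for $y\in Y$ and $1\le j\le r$, lie in a single square class and satisfy $T(q(y,z_j))\le2$. Then
\begin{align*}
\log|Y|\ll r+\log(d\ell)+r^{2}2^{-r}d\ell .
\end{align*}
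\end{lem}

\begin{proof}
Put
\begin{align*}
M=2^{r}\quad\text{and}\quad\theta=\frac12\bigl(12(r+1)\delta_F\bigr)^{-2rd/(M-1)}.
\end{align*}
By Lemma \ref{lem:trace}(iii), $e^{-d\ell}/d\le\varphi_1(y)^2\le2$ for $y\in Y$. So the numbers $\log|\varphi_1(y)|$ lie in an interval of length $d\ell$. We can therefore divide $Y$ into at most $10d\ell/\theta$ parts, on each of which
\begin{align*}
1\le\varphi_1(y)/u_0\le1+\theta/2
\end{align*}
for some real $u_0\ne0$ depending on the part. Since $\log(1/\theta)\ll1+r^22^{-r}d\ell$, it suffices to show that each part $Y'$ has at most $rM$ elements.

Let $\beta$ be one of the elements $q(y,z_j)$, fixed from now on. For $y\in Y$ and $1\le j\le r$, there is a unique $\gamma_j(y)\in\OF$ such that
\begin{align*}
\gamma_j(y)^2=\beta\,q(y,z_j)\quad\text{and}\quad\sigma_1(\gamma_j(y))>0 .
\end{align*}
Given $y_1,\ldots,y_M\in Y'$, consider
\begin{align*}
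\Theta=\det\Bigl(\beta^{\,r-|I|}\prod_{j\in I}\gamma_j(y_m)\Bigr)_{m,I}\in\OF ,
\end{align*}
where $1\le m\le M$ and $I$ runs over the subsets of $\{1,\ldots,r\}$. We claim that $\Theta=0$.

Put $\Theta_i=(t_i/\mu)^{rM}\sigma_i(\Theta)$. This is the determinant obtained by replacing $\beta$ and $\gamma_j(y_m)$ with $x_i(\beta)$ and $x_i(\gamma_j(y_m))$. These numbers are bounded in absolute value by
\begin{align*}
b_{im}=x_i(\beta)+\sum_{j=1}^{r}x_i(q(y_m,z_j)).
\end{align*}
Since $\sum_i b_{im}\le2(r+1)$, we have
\begin{align}\label{eq:all-places}
|\Theta_i|\le M!\prod_{m=1}^{M}b_{im}^{\,r}
\quad\text{and}\quad
\prod_{i=1}^{d}b_{im}\le\left(\frac{2(r+1)}{d}\right)^{d}.
\end{align}

We improve the first bound for $i=1$. Put $\zeta_j=\varphi_1(z_j)$, $u_m=\varphi_1(y_m)$ and
\begin{align*}
f_j(u)=u^2-\zeta_ju+\zeta_j^2 .
\end{align*}
The roots of $f_j$ are $\zeta_j(1\pm\sqrt{-3})/2$. Their distance from a real number $u$ is at least $\sqrt3|u|/2$. Hence $f_j$ has a holomorphic square root $g_j$ near the disc $|u-u_0|\le|u_0|/2$ which is positive at the real points of the disc. By the choice of the sign of $\gamma_j$, we have $\Theta_1=\det(G_I(u_m))$, where
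\begin{align*}
G_I(u)=x_1(\beta)^{r-|I|/2}\prod_{j\in I}g_j(u).
\end{align*}
If $u$ lies in the disc, then $|u-u_m|\le|u_m|$, and so $|u-\xi|\le3|u_m-\xi|$ for each root $\xi$ of $f_j$. It follows that $|g_j(u)|\le3g_j(u_m)$ and $|G_I(u)|\le3^{r}b_{1m}^{\,r}$.

The function
\begin{align*}
\Phi(s)=\det\bigl(G_I(u_0+s(u_m-u_0))\bigr)_{m,I}
\end{align*}
is holomorphic for $|s|\le1/\theta$. Its $m$th row is $\sum_{k\ge0}s^{k}(u_m-u_0)^{k}\mathbf{c}_k$, with vectors $\mathbf{c}_k$ independent of $m$. When we expand by multilinearity, only terms with $M$ distinct values of $k$ survive. So $\Phi$ vanishes to order at least $M(M-1)/2$ at $s=0$, and the Schwarz lemma gives
\begin{align}\label{eq:first-place}
|\Theta_1|=|\Phi(1)|\le\theta^{M(M-1)/2}\,3^{rM}M!\prod_{m=1}^{M}b_{1m}^{\,r}.
\end{align}
By \eqref{eq:all-places}, \eqref{eq:first-place}, Lemma \ref{lem:trace}(ii) and $M!\le2^{rM}$,
\begin{align*}
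|\nr_{F/\mathbb{Q}}(\Theta)|=\mu^{rMd}\prod_{i=1}^{d}|\Theta_i|
\le\Bigl(\theta^{(M-1)/2}\bigl(12(r+1)\delta_F\bigr)^{rd}\Bigr)^{M}<1 .
\end{align*}
This proves the claim.

Consequently, the vectors $(G_I(\varphi_1(y)))_I$ with $y\in Y'$ do not span $\mathbb{R}^{M}$. So there are real numbers $c_I$, not all zero, such that
\begin{align*}
G=\sum_{I}c_I\prod_{j\in I}g_j
\end{align*}
vanishes at $\varphi_1(y)$ for every $y\in Y'$. The polynomials $f_j$ are squarefree. They are also pairwise coprime, because their roots have the distinct real parts $\zeta_j/2$. Thus the products $\prod_{j\in I}g_j$ form a basis of the field $\mathbb{C}(u,g_1,\ldots,g_r)$ over $\mathbb{C}(u)$, and $G\ne0$. The norm of $G$ to $\mathbb{C}(u)$ is the product of the $M$ functions obtained by changing the signs of the $g_j$. It is a nonzero polynomial of degree at most $rM$ that vanishes at the distinct points $\varphi_1(y)$, $y\in Y'$. Hence $|Y'|\le rM$.
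\end{proof}

The next lemma is a form of Alon's bound \cite{alon} for nearly orthogonal vectors.

\begin{lem}\label{lem:orthogonal}
Let $0<\varepsilon\le1/8$, $D\ge1$ and $k=\lceil48\varepsilon^{2}D\rceil$. If $v_1,\ldots,v_N$ are unit vectors in $\mathbb{R}^{D}$ with $|v_i\cdot v_j|\le2\varepsilon$ for $i\ne j$, then $N\le\varepsilon^{-2k}$.
\end{lem}

\begin{proof}
The symmetric matrix $W=((v_i\cdot v_j)^{k})$ has rank at most
\begin{align*}
R=\binom{D+k-1}{k}\le\bigl(e(1+D/k)\bigr)^{k}\le(8\varepsilon^{2})^{-k},
\end{align*}
because $4\varepsilon^{2}e(1+D/k)\le e(1/16+1/12)<1/2$. Applying the Cauchy--Schwarz inequality to the eigenvalues of $W$, we obtain
\begin{align*}
N^{2}=(\operatorname{tr}W)^{2}\le R\operatorname{tr}(W^{2})\le R\bigl(N+N^{2}(2\varepsilon)^{2k}\bigr)\le RN+N^{2}/2 .
\end{align*}
Therefore $N\le2R\le\varepsilon^{-2k}$.
\end{proof}

\begin{prop}\label{prop:few}
Let $0<\varepsilon\le1/8$ and $n\ge s(F)$. Suppose that $S_a(\varepsilon)$ is nonempty and spans a $\mathbb{Q}$-space of dimension at most $D$. Then for every integer $r\ge1$,
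\begin{align*}
\log|S_a(\varepsilon)|\ll r(\varepsilon^{2}D+1)\log(1/\varepsilon)+r\log n+\log(d\ell)+r^{2}2^{-r}d\ell .
\end{align*}
\end{prop}

\begin{proof}
Put $S=S_a(\varepsilon)$ and $K=\varepsilon^{-2\lceil48\varepsilon^{2}D\rceil}$. Join distinct $y,z\in S$ by an edge if $|\langle y,z\rangle|>2\varepsilon$. Since $\langle y,y\rangle\ge1$ on $S$, Lemma \ref{lem:orthogonal} shows that independent sets in this graph have at most $K$ vertices. By Tur\'an's theorem, at least $|S|^{2}/K$ ordered pairs $(y,z)\in S^{2}$, including those with $y=z$, satisfy $|\langle y,z\rangle|>2\varepsilon$. Since $S=-S$, half of them satisfy $\langle y,z\rangle>2\varepsilon$. For each such pair,
\begin{align*}
T(q(y,z))=\langle y,y\rangle+\langle z,z\rangle-\langle y,z\rangle<2 ,
\end{align*}
so $q(y,z)$ is indecomposable by Lemma \ref{lem:trace}(i). Put $p=1/(2Kn)$. Then there is $E\subseteq S^{2}$ with $|E|\ge p|S|^{2}$ such that the elements $q(y,z)$, $(y,z)\in E$, lie in one square class and satisfy $T(q(y,z))<2$.

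If $p|S|<2r$, the assertion is clear. Otherwise we count as in \cite{kst}. By the convexity of $u\mapsto\max(u-r,0)^{r}$, the number of tuples $(y,z_1,\ldots,z_r)$ with distinct $z_j$ and all $(y,z_j)\in E$ is at least
\begin{align*}
|S|\,(p|S|-r)^{r}\ge|S|^{r+1}(p/2)^{r}.
\end{align*}
So there are distinct $z_1,\ldots,z_r\in S$ and a set $Y\subseteq S$ with $|Y|\ge(p/2)^{r}|S|$ such that $(y,z_j)\in E$ for all $y\in Y$ and all $j$. Thus
\begin{align*}
\log|S|\le r\log(4Kn)+\log|Y| ,
\end{align*}
and Lemma \ref{lem:determinant} completes the proof.
\end{proof}

\section{Square classes of indecomposables}\label{sec:classes}

We begin with an upper bound. The norm estimate in its proof is due to Kala and Yatsyna \cite{kala-yatsyna}.

\begin{lem}\label{lem:upper}
We have $s(F)\le(4\delta_F^{2})^{d}$.
\end{lem}

\begin{proof}
Let $\alpha\in\OF^{+}$ with $\nr_{F/\mathbb{Q}}(\alpha)>\Delta_F$. By Minkowski's theorem, there is $y\in\OF\setminus\{0\}$ with $\alpha-y^{2}\in\OF^{+}$. So indecomposables have norm at most $\Delta_F$. There are at most $\Delta_F^{2}\zeta_F(2)\le\Delta_F^{2}\zeta(2)^{d}$ integral ideals of norm at most $\Delta_F$, and the generators of a principal ideal lie in $2^{d}$ square classes. Since $\zeta(2)<2$, the lemma follows.
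\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:classes}]
If $\ell>d$, the assertion follows from $s(F)\ge1$ as soon as $c\le\log2$ and $C\ge1$. So we assume that $\ell\le d$.

Put $n=s(F)$, let $0<\varepsilon\le\min(1/8,1/\ell)$, and write $\lambda=\log(1/\varepsilon)$. By Lemma \ref{lem:trace}(i), $A(\varepsilon)$ consists of indecomposables. It is therefore covered by at most $n$ sets of the form $\{ay^{2}\mid y\in S_a(\varepsilon)\}$. Apply Proposition \ref{prop:few} to each of them, with $D=d$ and $r=\lceil3\lambda/\log2\rceil$. Here
\begin{align*}
r^{2}2^{-r}d\ell\ll\lambda^{2}\varepsilon^{3}d\ell\le\lambda^{2}\varepsilon^{2}d .
\end{align*}
Comparing with Proposition \ref{prop:many}, we find an absolute constant $C_0$ such that
\begin{align}\label{eq:comparison}
\frac{\varepsilon d}{\ell}\le C_0\bigl(\lambda^{2}\varepsilon^{2}d+\lambda^{2}+\lambda\log n+\log d\bigr).
\end{align}
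Take $\varepsilon=\eta/(\ell\log^{2}(2\ell))$, where $0<\eta\le1/20$. Then $\lambda\ll\log(1/\eta)\log(2\ell)$, and hence $\lambda^{2}\varepsilon\ll\eta\log^{2}(1/\eta)/\ell$. We fix an absolute value of $\eta$ so small that $C_0\lambda^{2}\varepsilon\le1/(2\ell)$. Then \eqref{eq:comparison} gives
\begin{align*}
\log n\ge\frac{\varepsilon d}{2C_0\ell\lambda}-\lambda-\frac{\log d}{\lambda}.
\end{align*}
Since $1\le\lambda\ll\log(2\ell)\ll\log d$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:exponential}]
By Hermite's theorem, only finitely many fields of each degree satisfy $\delta_F\le\delta$. For large $d$, the assertions follow from Theorem \ref{thm:classes}, Lemma \ref{lem:upper} and \eqref{eq:s-le-n}.
\end{proof}

\section{Degree bounds}\label{sec:degree}

In this section, $L=\mathfrak{a}_1v_1\perp\cdots\perp\mathfrak{a}_nv_n$ is a universal diagonal $\OF$-lattice, where the $\mathfrak{a}_j$ are fractional ideals. Put $a_j=Q(v_j)$. Then $\mathfrak{a}_j\subseteq\Lambda_{a_j}$, so every $\alpha\in\OF^{+}$ can be written as
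\begin{align}\label{eq:representation}
\alpha=a_1y_1^{2}+\cdots+a_ny_n^{2},\qquad y_j\in\Lambda_{a_j}.
\end{align}
If $\alpha$ is indecomposable, then exactly one $y_j$ is nonzero. We put
\begin{align*}
X=(3d)^{nd}.
\end{align*}

When $\ell$ is large, Lemma \ref{lem:trace}(iii) no longer prevents a nearly minimal element from being very small at almost all embeddings, and Proposition \ref{prop:many} is too weak. The following consequence of \eqref{eq:representation} takes its place.

\begin{lem}\label{lem:box}
Let $b_1,\ldots,b_d>0$, and suppose that no $\alpha\in\OF^{+}$ satisfies $\sigma_i(\alpha)<b_i$ for all $i$. Then at most $X$ elements $\beta\in\OF$ satisfy $|\sigma_i(\beta)|<b_i$ for all $i$.
\end{lem}

\begin{proof}
For $k=1,\ldots,d$ in turn, replace $b_k$ with the least value of $\sigma_k(\alpha)$ among the $\alpha\in\OF^{+}$ with $\sigma_i(\alpha)<b_i$ for all $i\ne k$. Such elements exist, for instance among the squares, by Minkowski's theorem. Let $\alpha_k$ attain this least value. Each step preserves the hypothesis and does not decrease $b_k$, so it suffices to treat the final values of the $b_i$. The element $\gamma=\alpha_1+\cdots+\alpha_d$ then satisfies $b_i\le\sigma_i(\gamma)\le db_i$ for all $i$.

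If $|\sigma_i(\beta)|<b_i$ for all $i$, then $0<\sigma_i(\gamma+\beta)<(d+1)b_i$. Write $\gamma+\beta$ as in \eqref{eq:representation}, and put
\begin{align*}
\|y\|_j=\max_i\,(\sigma_i(a_j)/b_i)^{1/2}|\sigma_i(y)| .
\end{align*}
Then $\|y_j\|_j\le\sqrt{d+1}$. By the hypothesis, $\|y\|_j\ge1$ for all nonzero $y\in\Lambda_{a_j}$. Comparing volumes, we see that there are at most $(2\sqrt{d+1}+1)^{d}\le(3d)^{d}$ possibilities for each $y_j$. Since $y_1,\ldots,y_n$ determine $\beta$, the lemma follows.
\end{proof}

\begin{lem}\label{lem:discriminant}
If $n<2^{d/2}$, then $\ell\ll nd^{2}\log d$.
\end{lem}

\begin{proof}
Let $\mathcal{B}$ be the set of $\beta\in\OF$ with $|\sigma_i(\beta)|<X$ for all $i$. For a unit $u$, put $b_i=X/|\sigma_i(u)|$. The $2X-1$ elements $k/u$, with $k\in\mathbb{Z}$ and $|k|<X$, satisfy $|\sigma_i(k/u)|<b_i$. By Lemma \ref{lem:box}, there is $\alpha\in\OF^{+}$ with $u\alpha\in\mathcal{B}$. So the sign pattern of every unit occurs in $\mathcal{B}$.

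Totally positive units are indecomposable, since a sum of two elements of $\OF^{+}$ has norm greater than $1$. By \eqref{eq:s-le-n}, they lie in at most $n$ of the $2^{d}$ classes in $\OF^{\times}/\OF^{\times2}$. Hence the units have at least $2^{d}/n>2^{d/2}$ sign patterns. The elements of a proper subfield of $F$ have at most $2^{d/2}$ sign patterns, so $\mathcal{B}$ generates $F$.

Let $V_k$ be the $\mathbb{Q}$-span of the products of at most $k$ elements of $\mathcal{B}$. The chain $\mathbb{Q}=V_0\subseteq V_1\subseteq\cdots$ increases strictly until it reaches $F$, so $V_d=F$. Thus $F$ has a $\mathbb{Q}$-basis of integers whose conjugates are at most $X^{d}$ in absolute value. This gives $\Delta_F^{1/2}\le d!\,X^{d^{2}}$, and hence $\delta_F\le d^{2}X^{2d}$.
\end{proof}

Let $a\in\{a_1,\ldots,a_n\}$. We say that $w\in\mathbb{R}_{\ge0}^{d}$ \emph{removes} a subset $S$ of $\Lambda_a$ if for every $y\in S$ there is an index $i$ with $e^{w_i}x_i(ay^{2})\ge2$. The \emph{cost} of $w$ is $w_1+\cdots+w_d$.

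\begin{lem}\label{lem:removal}
Let $0<\varepsilon\le1$, and suppose that $S=S_a(\varepsilon)$ is nonempty. Let $D$ be the dimension of the $\mathbb{Q}$-span of $S_a(1)$. Then the following hold.
\begin{enumerate}[label=\rm(\roman*), leftmargin=*]
\item Some $w$ of cost $\ll D\log d$ removes $S$.
\item Some $w$ of cost $\ll n(d/D)^{2}\log d\,\log|S|$ removes $S$.
\end{enumerate}
\end{lem}

\begin{proof}
We use the maps $\varphi_i$ of Section \ref{sec:squares}, so that $x_i(ay^2)=\varphi_i(y)^2$. Choose $\mathbb{Q}$-linearly independent $z_1,\ldots,z_D\in S_a(1)$.

(i) The $d\times D$ matrix $(\varphi_i(z_m))$ has rank $D$. Choose a set $I$ of $D$ rows whose minor has the largest absolute value. By Cramer's rule, every row is a linear combination of these rows with coefficients in $[-1,1]$. So for $y\in S$,
\begin{align*}
1\le\sum_{i=1}^{d}\varphi_i(y)^{2}\le dD^{2}\max_{i\in I}\varphi_i(y)^{2}.
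\end{align*}
Take $w_i=\log(2d^{3})$ for $i\in I$, and $w_i=0$ otherwise.

(ii) Put $H=\lceil6d^{2}X^{2/D}\rceil$ and $\tau=1/(5d^{2}H)$. For $y\in S$, let
\begin{align*}
I(y)=\{i\mid|\varphi_i(y)|\ge\tau\}.
\end{align*}
We claim that $|I(y)|>D/2$. Suppose not, and consider the $H^{D}$ distinct elements
\begin{align*}
\beta=ay(k_1z_1+\cdots+k_Dz_D)\in\OF,\qquad k_m\in\{0,1,\ldots,H-1\}.
\end{align*}
They satisfy $|x_i(\beta)|\le\sqrt2\,dH|\varphi_i(y)|$. Thus $|x_i(\beta)|\le2dH$ for all $i$, and $|x_i(\beta)|<1/(2d)$ for $i\notin I(y)$. Cover $[-2dH,2dH]$ by at most $5d^{2}H$ half-open intervals of length $1/d$. By the pigeonhole principle, there is a set of at least
\begin{align*}
\frac{H^{D}}{(5d^{2}H)^{D/2}}=\left(\frac{H}{5d^{2}}\right)^{D/2}>X
\end{align*}
of the elements $\beta$ on which each $x_i$ with $i\in I(y)$ stays in a single interval. Subtracting one of them from all of them, we obtain more than $X$ elements $\beta'\in\OF$ with $|x_i(\beta')|<1/d$ for all $i$. By Lemma \ref{lem:trace}(i), no $\alpha\in\OF^{+}$ satisfies $x_i(\alpha)<1/d$ for all $i$. This contradicts Lemma \ref{lem:box} with $b_i=\mu/(dt_i)$, and the claim is proved.

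Now choose $k=\lfloor(2d/D)\log|S|\rfloor+1$ indices independently and uniformly from $\{1,\ldots,d\}$. They all miss a given $I(y)$ with probability at most $e^{-kD/(2d)}<1/|S|$. So some set $I$ with $|I|\le k$ meets every $I(y)$. Take $w_i=\log(2/\tau^{2})$ for $i\in I$, and $w_i=0$ otherwise. Then $w$ removes $S$. Since $|S|\ge2$ and $D\le d$, we have
\begin{align*}
k\ll\frac{d}{D}\log|S|\quad\text{and}\quad\log(2/\tau^{2})\ll\frac{nd}{D}\log d ,
\end{align*}
which gives the stated cost.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rank}]
Suppose that $d$ is large and $n\le\log d/(50\log\log d)$. Then $n\le\log d$, and $\ell\le d^{3}$ by Lemma \ref{lem:discriminant}. Let $D_j$ be the dimension of the $\mathbb{Q}$-span of $S_{a_j}(1)$, and put $P=\log^{6}d$.

One of the $n+1$ disjoint intervals $(P^{-2k},P^{-2k+2}]$, $1\le k\le n+1$, contains none of the numbers $D_j/d$. For this $k$, put $\varepsilon=P^{-2k+1}$. Since $6(2n+1)\log\log d\le\frac14\log d$ for large $d$, we have
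\begin{align*}
d^{-1/4}\le\varepsilon\le1/8 .
\end{align*}
For every $j$, either $D_j\le\varepsilon d/P$ or $D_j>\varepsilon dP$.

We show that each set $S_j=S_{a_j}(\varepsilon)$ is removed by some $w^{(j)}$ of cost
\begin{align}\label{eq:cost}
\ll\frac{n\log^{3}d}{P}\,\varepsilon d .
\end{align}
This is trivial if $S_j$ is empty. If $D_j\le\varepsilon d/P$, it follows from Lemma \ref{lem:removal}(i). So assume that $S_j$ is nonempty and $D_j>\varepsilon dP$. By \eqref{eq:s-le-n} and Proposition \ref{prop:few} with $r=\lceil5\log d/\log2\rceil$,
\begin{align*}
\log|S_j|\ll(\varepsilon^{2}D_j+1)\log^{2}d .
\end{align*}
By Lemma \ref{lem:removal}(ii), $S_j$ can be removed at cost
\begin{align*}
\ll n\log^{3}d\left(\frac{\varepsilon^{2}d^{2}}{D_j}+\frac{d^{2}}{D_j^{2}}\right)
\le n\log^{3}d\left(\frac{\varepsilon d}{P}+\frac{1}{\varepsilon^{2}P^{2}}\right).
\end{align*}
Since $\varepsilon^{-2}\le d^{1/2}\le\varepsilon d$, this proves \eqref{eq:cost}.

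Put $w=w^{(1)}+\cdots+w^{(n)}$. Then $w$ removes every $S_j$, and by \eqref{eq:cost} its cost is $\ll\varepsilon d/\log d$. So $\overline{w}\le\varepsilon/2$ for large $d$. By Lemma \ref{lem:trace}(iv), there is $\alpha\in\OF^{+}$ with
\begin{align}\label{eq:final}
\sum_{i=1}^{d}e^{w_i}x_i(\alpha)\le1+\varepsilon<2 .
\end{align}
Since all $w_i\ge0$, we have $T(\alpha)\le1+\varepsilon$. Hence $\alpha$ is indecomposable, and \eqref{eq:representation} shows that $\alpha=a_jy^{2}$ for some $j$ and some $y\in S_j$. As $w$ removes $S_j$, one term of the sum in \eqref{eq:final} is at least $2$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:degree}]
Assertion (i) is immediate from Theorem \ref{thm:rank}. By the Hasse--Minkowski theorem \cite[\S66]{omeara}, a totally positive definite space of dimension at least four represents every totally positive element of $F$. So an ADC lattice on such a space is universal, and (ii) follows from (i).
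\end{proof}

\begin{thebibliography}{99}

\bibitem{alon}
N. Alon, \textit{Perturbed identity matrices have high rank: proof and applications}, Combin. Probab. Comput. \textbf{18} (2009), 3--15.

\bibitem{blomer-kala}
V. Blomer and V. Kala, \textit{Number fields without $n$-ary universal quadratic forms}, Math. Proc. Cambridge Philos. Soc. \textbf{159} (2015), 239--252.

\bibitem{bombieri-pila}
E. Bombieri and J. Pila, \textit{The number of integral points on arcs and ovals}, Duke Math. J. \textbf{59} (1989), 337--357.

\bibitem{ckr}
W.~K. Chan, M.-H. Kim and S. Raghavan, \textit{Ternary universal integral quadratic forms over real quadratic fields}, Japan. J. Math. \textbf{22} (1996), 263--273.

\bibitem{clark}
P.~L. Clark, \textit{Euclidean quadratic forms and ADC forms: I}, Acta Arith. \textbf{154} (2012), 137--159.

\bibitem{he}
Z. He, \textit{Class numbers and finiteness of norm Euclidean quadratic lattices over algebraic number fields}, (2026), arXiv:2610.37377.

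\bibitem{kala}
V. Kala, \textit{Universal quadratic forms and indecomposables in number fields: a survey}, Commun. Math. \textbf{31} (2023), 81--114.

\bibitem{kkoy}
V. Kala, S.~D. Kominers, M. Oller and P. Yatsyna, \textit{Kitaoka's Conjecture on universal quadratic forms is true}, (2026), arXiv:2611.37744.

\bibitem{kala-yatsyna}
V. Kala and P. Yatsyna, \textit{On Kitaoka's conjecture and lifting problem for universal quadratic forms}, Bull. Lond. Math. Soc. \textbf{55} (2023), 854--864.

\bibitem{kyz}
V. Kala, P. Yatsyna and B. \.Zmija, \textit{Real quadratic fields with a universal quadratic form of given rank have density zero}, (2023), arXiv:2302.12080.

\bibitem{kim-octonary}
B.~M. Kim, \textit{Universal octonary diagonal forms over some real quadratic fields}, Comment. Math. Helv. \textbf{75} (2000), 410--414.

\bibitem{kst}
T. K\H{o}v\'ari, V.~T. S\'os and P. Tur\'an, \textit{On a problem of K. Zarankiewicz}, Colloq. Math. \textbf{3} (1954), 50--57.

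\bibitem{laurent}
M. Laurent, \textit{Sur quelques r\'esultats r\'ecents de transcendance}, Ast\'erisque \textbf{198--200} (1991), 209--230.

\bibitem{martinet}
J. Martinet, \textit{Tours de corps de classes et estimations de discriminants}, Invent. Math. \textbf{44} (1978), 65--73.

\bibitem{omeara}
O.~T. O'Meara, \textit{Introduction to Quadratic Forms}, Classics in Mathematics, Springer, Berlin, 2000.

\bibitem{siegel}
C.~L. Siegel, \textit{Sums of $m$th powers of algebraic integers}, Ann. of Math. (2) \textbf{46} (1945), 313--339.

\bibitem{yatsyna}
P. Yatsyna, \textit{Universal quadratic forms have unbounded rank in every degree}, (2026), arXiv:2611.39917.

\end{thebibliography}
\end{document}
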